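\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{booktabs}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{exrule}{Exchange Rule}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}[1]{#1^{\mathrm{in}}}
\newcommand{\out}[1]{#1^{\mathrm{out}}}

\title{\bf An Additive-One Approximation for\\ Directed Minimum-Degree Spanning Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The directed minimum-degree spanning tree problem asks for an
  out-branching of a digraph whose maximum out-degree has the least
  possible value $\Delta^*$.  F\"urer and Raghavachari approximated the
  undirected problem to within one of optimal.  For digraphs, Bansal,
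  Khandekar, and Nagarajan [SIAM J. Comput., 39:1413--1431] achieved
  out-degree $\Delta^*+2$.  We give a deterministic polynomial-time
  algorithm that achieves $\Delta^*+1$, which is best possible unless
  $\mathrm{P}=\mathrm{NP}$.  The algorithm brings an acyclic fractional
  solution to a local optimum, and finds in it a vertex at which the
  instance can be reduced.  By a second exchange argument, every
  $k$-arc-strong digraph has an out-branching in which each vertex of
  out-degree $d$ has at most $\lceil (d-1)/k\rceil+1$ children.  This is
  sharp for all $d\ge k\ge 2$.  Thus a conjecture of Bang-Jensen,
  Thomass\'e, and Yeo is true after rounding up, and false without it.
\end{abstract}

\section{Introduction}
An {\em out-branching} of a digraph $D=(V,E)$, also called a spanning
arborescence, is a spanning tree whose arcs all point away from a root
$r$.  One exists as soon as every vertex is reachable from $r$, and any
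graph search finds it.  The tree found in this way may, however, give a
few vertices most of the children.  This is undesirable when, as in
broadcasting, a vertex has to do some work for each child.  Spanning
trees of small degree have therefore been studied extensively, and in
undirected graphs their approximability is known.  F\"urer and
Raghavachari~\cite{FR94} find a spanning tree whose maximum degree
exceeds the optimum by at most one, and Singh and Lau~\cite{SL15} extend
this to graphs with edge costs.

This paper is about the {\em directed minimum-degree spanning tree}
problem: given $D$ and $r$, find an out-branching rooted at $r$ whose
maximum out-degree is as small as possible.  We denote the optimum by
$\Delta^*$.  The problem is NP-hard, because an out-branching of
out-degree one is a Hamiltonian path.  F\"urer and
Raghavachari~\cite{FR90} gave a logarithmic approximation in 1990.
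Local search later gave out-degree $O(\Delta^*+\log n)$ in
quasi-polynomial time, where $n=|V|$~\cite{KR01,KKRR04}.  Iterative
rounding gave first $2\Delta^*+2$~\cite{LNSS09} and then
$\Delta^*+2$~\cite{BKN09}.  To our knowledge the last bound has not been
improved (see Table~\ref{tab:history}), and it leaves open whether the
undirected guarantee can be attained in digraphs.  We show that it can.

\begin{theorem}\label{thm:approx}
  Given a digraph in which every vertex is reachable from $r$, we can
  find in polynomial time an out-branching rooted at $r$ with maximum
  out-degree at most $\Delta^*+1$.
\end{theorem}

\begin{table}[ht]
  \caption{Guarantees for the minimum-degree spanning tree problem.}
  \label{tab:history}
  \medskip
  \centering
  \begin{tabular}{l|l r r}
    \toprule
    Input & Degree & Reference & Remark\\
    \midrule
    graphs & $\Delta^*+1$ & F\"urer and Raghavachari~\cite{FR94} &\\
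    \midrule
    & $O(\Delta^*\log n)$ & F\"urer and Raghavachari~\cite{FR90} &\\
    & $O(\Delta^*+\log n)$ & Krishnan and Raghavachari~\cite{KR01} &
    \emph{quasi-poly.}\\
    digraphs & $2\Delta^*+2$ & Lau et al.~\cite{LNSS09} &\\
    & $\Delta^*+2$ & Bansal et al.~\cite{BKN09} &\\
    & $\Delta^*+1$ & This paper &\\
    \bottomrule
  \end{tabular}
\end{table}

Our algorithm allows each vertex $v$ its own bound $b(v)$, a nonnegative
integer.  It rounds the usual linear relaxation, in which $\delta^-(S)$
is the set of arcs entering $S$ and $\delta^+(v)$ is the set of arcs
leaving $v$:
\begin{equation}\label{eq:lp}
  \begin{aligned}
    x(\delta^-(S)) &\ge 1 && \text{for all nonempty } S\subseteq V\setminus\{r\},\\
    x(\delta^+(v)) &\le b(v) && \text{for all } v\in V,\\
    x(e) &\ge 0 && \text{for all } e\in E.
  \end{aligned}
\end{equation}

\begin{theorem}\label{thm:main}
  If \eqref{eq:lp} is feasible, then we can find in polynomial time an
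  out-branching rooted at $r$ in which every vertex $v$ has out-degree
  at most $b(v)+1$.
\end{theorem}
Theorem~\ref{thm:approx} follows by taking for $b$ the least integer
constant that makes \eqref{eq:lp} feasible, which is at most $\Delta^*$.

Our algorithm resembles in outline the $2k$-vertex kernel of Li, Wang, Chen,
and Cao~\cite{LWCC14} for maximum internal spanning tree.  They apply
local exchanges to a spanning tree until none is left, prove that such a
tree is either good enough or exhibits a reducible structure, and then
reduce and repeat.  The difficulty in a digraph is that taking one child
away from a vertex may require rerouting a long path, and every vertex
of that path may gain a child.  We therefore make the exchanges on a
fractional object, a flow with acyclic support.  A vertex not yet
handled may forward up to one unit of rerouted flow, and this unit is
the only violation of its bound that ever occurs.  The reducible
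structure is a vertex that receives a whole unit, and we prove that every
local optimum has one.  When all vertices have been handled, we are left
with an acyclic digraph, on which the problem can be solved exactly, as
Bang-Jensen, Thomass\'e, and Yeo observed~\cite{BTY03}.  The walk by
which we find an exchange is similar to the alternating cycles of
Dinitz, Garg, and Goemans~\cite{DGG99} for unsplittable flow.

A closely related question is how small the degrees can be made when $D$
is {\em $k$-arc-strong}, i.e., when every nonempty proper subset of $V$
is entered by at least $k$ arcs.  Bang-Jensen, Thomass\'e, and
Yeo~\cite{BTY03} conjectured that such a digraph has an out-branching
$T$ with $d^+_T(v)\le d^+_D(v)/k+1$ for all $v$, where $d^+$ denotes
out-degree.  They proved this for $k=2$.  The rounding theorem of
\cite{BKN09}, applied to $x\equiv 1/k$, gives
$\lceil d^+_D(v)/k\rceil+2$.  In the same way Theorem~\ref{thm:main}
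gives $\lceil d^+_D(v)/k\rceil+1$, the conjectured bound rounded up.  We
also determine the exact answer.

\begin{theorem}\label{thm:strong}
  Let $k\ge 2$.
  \begin{enumerate}[(1)]
  \item Every $k$-arc-strong digraph $D$ has an out-branching $T$, with
    any prescribed root, such that
    $d^+_T(v)\le\lceil (d^+_D(v)-1)/k\rceil+1$ for all $v$.
  \item For every $d\ge k$ there is a simple $k$-arc-strong digraph $D$
    in which every out-branching $T$, whatever its root, has a vertex
    $v$ with $d^+_D(v)=d$ and $d^+_T(v)\ge\lceil (d-1)/k\rceil+1$.
  \end{enumerate}
\end{theorem}
For $d=k+2$, part (2) forces three children where the conjecture allows
$2+2/k$.  Without rounding, the conjecture thus fails for every
$k\ge 3$.  The expression in part (1) also appears in a theorem of
Hasanvand~\cite{Has22} on undirected graphs with $k$ edge-disjoint
spanning trees.

For part (1) we apply exchanges to the out-branching itself.  As in
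\cite{LWCC14}, we cut a locally optimal tree into subtrees, and obtain
many disjoint sets with few neighbors.  The same argument proves the next
theorem.  A {\em source component} is a strong component that no arc
enters, and $b(W)=\sum_{w\in W}b(w)$.

\begin{theorem}\label{thm:win}
  Let every vertex of $D$ be reachable from $r$.  Suppose that for each
  nonempty $W\subseteq V$, at most $b(W)+1$ source components of $D-W$
  avoid $r$.  Then $D$ has an out-branching rooted at $r$ in which every
  vertex $v$ has out-degree at most $b(v)+1$.
\end{theorem}
For symmetric digraphs, with $b(r)=\Delta-1$ and $b(v)=\Delta-2$
elsewhere, this is Win's theorem~\cite{Win89} on spanning trees of
maximum degree $\Delta$.  Our proof combines an extremal choice in the
manner of Ellingham and Zha~\cite{EZ00} and Haxell~\cite{Hax95} with the
count of disjoint subtrees used by Krishnan and
Raghavachari~\cite{KR01}.  Unlike Theorem~\ref{thm:main},
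Theorems~\ref{thm:strong}(1) and \ref{thm:win} are existence statements;
we do not know whether their trees can be found in polynomial time.

\section{A local exchange procedure}\label{sec:local}
Digraphs have no loops, but may have parallel arcs unless they are called
simple.  For a vector $y$ indexed by arcs, $y^-(v)$ and $y^+(v)$ denote
its sums over the arcs entering and leaving $v$.  The {\em support} of
$y$ is the set of arcs on which it is positive.  In this section and the
next we assume that no arc enters $r$, since such arcs can be deleted.
We fix a solution $x$ of \eqref{eq:lp}.  One can be computed in
polynomial time, because the separation problem is a minimum cut problem.
The algorithm never changes $x$.

The algorithm maintains a set $R\ni r$ of {\em settled} vertices.  The
vertices of $N=V\setminus R$ are {\em open}.  For $v\in N$, let $z_R(v)$
be the sum of $x$ over the arcs from $R$ to $v$.

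\begin{definition}
  A {\em plan} for $R$ is a triple $(f,g,s)$ of nonnegative vectors,
  with $f$ indexed by $E$, $g$ by the arcs from $R$ to $N$, and $s$ by
  $R$, such that
  \begin{align}
    f^-(u) &= 1 && \text{for } u\in R\setminus\{r\}, \tag{P1}\label{p1}\\
    f^+(u)+g^+(u)+s(u) &= b(u)+1 && \text{for } u\in R, \tag{P2}\label{p2}\\
    f^+(v)\le f^-(v) &\le 1 && \text{for } v\in N, \tag{P3}\label{p3}\\
    f^-(v)-f^+(v)+g^-(v) &\ge z_R(v) && \text{for } v\in N. \tag{P4}\label{p4}
  \end{align}
  The plan is {\em acyclic} if the support of $f$ has no directed cycle.
  An open vertex $v$ is {\em full} if $f^-(v)=1$.
\end{definition}
Informally, the settled vertices owe each open vertex $v$ the amount
$z_R(v)$.  They can pay by the flow $f$, which may pass through other
open vertices.  They can also pay by $g$, which cannot be forwarded but
is exempt from the acyclicity requirement.  The vector $s$ records unused
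capacity.

Fix an acyclic plan for a set $R\ne V$.  Let $A$ be the set of open
vertices from which $R$ can be reached in the support of $f$, and let
$B=N\setminus A$.  Let $F$ be the set of arcs in the support of $f$ whose
head is not in $B$.  By the definition of $B$,
\begin{equation}\label{eq:F}
  \text{no arc of $F$ has an end in $B$.}
\end{equation}
We will put new flow only on arcs with head in $B$, so that no cycle
through a settled vertex can arise.

\begin{definition}
  A {\em pocket} is a source component of $D[N]$ that is contained in
  $B$.  Let $B_0$ be the union of the pockets, and let
  $B_1=B\setminus B_0$.  An arc from $R$ to $B_0$ is an {\em entry}, and
  an arc from $R$ to $B_1$ is a {\em shortcut}.
\end{definition}

The {\em neighborhood} $\Pi$ of the plan is the polytope of all plans
$(f',g',s')$ for $R$ such that every arc in the support of $f'$ belongs
to $F$ or has its head in $B$.  It contains the plan itself.  We compare
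its points lexicographically, listing the variables in four groups:
\begin{enumerate}[(i)]
\item the variables $g$;
\item the variables $s$, and $f$ on shortcuts;
\item $f$ on $F$ and on entries;
\item $f$ on all other arcs.
\end{enumerate}
Within each group we follow an order of the variables that is fixed once
and for all.  In both exchange rules of this section, $\eps$ is a
sufficiently small positive number.

\begin{exrule}\label{rule:1}
  If $g(e)>0$ for an arc $e$ with head in $B$, then decrease $g(e)$ and
  increase $f(e)$ by $\eps$.
\end{exrule}

The second rule needs some preparation.  Each source component of $D[N]$
is a pocket or meets $A$.  Hence every open vertex is reachable from
$A\cup B_0$ in $D[N]$.  For $v\in B_1$, let $e_v$ be the last arc of a
shortest path from $A\cup B_0$ to $v$ in $D[N]$.  We also fix an
arbitrary open vertex $t$.

\begin{definition}
  The nodes of the {\em exchange graph} $\Gamma$ are the vertices of
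  $A\cup B_1$, the pockets, and two copies $\inn{u},\out{u}$ of each
  $u\in R$.  A vertex of $B_0$ is represented by its pocket.  A vertex
  $u\in R$ is represented by $\out{u}$ as the tail of an arc, and by
  $\inn{u}$ as the head of an arc.  There are three kinds of edges.
  \begin{enumerate}[(1)]
  \item Each arc $e$ that is an entry or belongs to $F$, and has
    $0<f(e)<1$, gives a {\em two-way edge} between its ends.
  \item Each positive variable of group (i) or (ii) gives a one-way
    {\em relief edge}.  For $g(e)$ or $f(e)$ it goes from the tail of $e$
    to the head of $e$.  For $s(u)$ it goes from $\out{u}$ to $t$.
  \item Each $v\in B_1$ gives a one-way {\em parent edge} from $v$ to
    the tail of $e_v$.
  \end{enumerate}
  A {\em cycle} of $\Gamma$ is a nonempty closed walk that repeats no
  node or edge and respects the directions of one-way edges.
\end{definition}
The graph $\Gamma$ may have parallel edges, but it has no loops.  Only
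two-way edges can be used to enter a copy of a settled vertex, or to
leave a pocket.  By \eqref{eq:F}, the two-way edges at a pocket are all
entries, and there is no two-way edge at a vertex of $B_1$.

\begin{exrule}\label{rule:2}
  Let $C$ be a cycle of $\Gamma$.  If all its edges are two-way, orient
  it so that the edge whose variable comes first is traversed from tail
  to head.  Then do the following.
  \begin{enumerate}[(a)]
  \item For each two-way edge $e$ of $C$, decrease $f(e)$ by $\eps$ if
    it is traversed from tail to head, and increase $f(e)$ by $\eps$
    otherwise.
  \item For each relief edge of $C$, decrease its variable by $\eps$.
  \item For each parent edge of $C$, leaving $v$ say, increase $f(e_v)$
    by $\eps$.
  \item For each pocket $S$ on $C$, let $y_1$ and $y_2$ be the vertices
    of $S$ at which $C$ arrives and leaves, respectively.  Increase $f$
    by $\eps$ along a path from $y_2$ to $y_1$ in $D[S]$.
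  \end{enumerate}
\end{exrule}
The path in (d) exists because $D[S]$ is strongly connected; it is empty
if $y_1=y_2$.

\begin{lemma}\label{lem:exchange}
  If an acyclic plan has no full vertex, then applying
  Rule~\ref{rule:1} or Rule~\ref{rule:2} to it gives a lexicographically
  smaller point of its neighborhood.
\end{lemma}
\begin{proof}
  Both rules decrease only positive variables, and increase $f$ only on
  $F$ and on arcs with head in $B$.  Since no vertex is full, the bounds
  $f^-(v)\le 1$ in \eqref{p3} remain valid for small $\eps$.  For
  $v\in N$ write $\beta(v)=f^-(v)-f^+(v)$.  For membership in $\Pi$ it
  remains to check that \eqref{p1} and \eqref{p2} are preserved, and
  that neither $\beta(v)$ nor $\beta(v)+g^-(v)$ decreases.  For
  Rule~\ref{rule:1} this is immediate.  That rule gives a smaller point
  because $g(e)$ precedes $f(e)$.

  Consider Rule~\ref{rule:2}.  If $C$ visits $\inn{u}$, then it arrives
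  by decreasing $f$ on an arc with head $u$ and leaves by increasing $f$
  on another such arc.  So \eqref{p1} is preserved.  If $C$ visits
  $\out{u}$, then it arrives by increasing one variable of \eqref{p2} at
  $u$ and leaves by decreasing another.  So \eqref{p2} is preserved.
  Steps (c) and (d) change only arcs of $D[N]$, and affect neither
  equation.

  An edge by which $C$ leaves an open vertex $v$ raises $\beta(v)$ by
  $\eps$.  An edge by which $C$ arrives at $v$ lowers $\beta(v)$ by
  $\eps$, with two exceptions: the relief edge of a variable $g(e)$
  lowers $g^-(v)$ by $\eps$ instead, and that of a variable $s(u)$
  lowers neither.  In a pocket, step (d) moves the gain from $y_2$ to
  $y_1$ and leaves $\beta$ unchanged elsewhere.  Every loss is thus
  matched by a gain in $\beta$ at the same vertex, and the new point
  lies in $\Pi$.

  No variable of groups (i) and (ii) increases.  If $C$ has a relief
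  edge, then one of them decreases, and the new point is smaller.
  Suppose that $C$ has no relief edge.  It can then enter a vertex of
  $B_1$ only by a parent edge.  Hence, if it had one parent edge, it
  would consist of parent edges only.  This is impossible, because each
  parent edge decreases the distance from $A\cup B_0$.  So all edges of
  $C$ are two-way.  Their variables are in group (iii), while those
  changed in (d) are in group (iv).  By our choice of orientation, the
  first variable that changes is decreased.
\end{proof}

An acyclic plan is {\em locally optimal} if it is the lexicographically
smallest point of its own neighborhood.  Applying the rules one at a time
might take too long, so we optimize over the whole neighborhood at once.

\begin{theorem}\label{thm:local}
  Given an acyclic plan for $R\ne V$, we can find a locally optimal plan
  for $R$ in polynomial time.  Its encoding length is polynomial in that
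  of $D$, $b$, and $x$.
\end{theorem}
\begin{proof}
  Compute the smallest point $(f',g',s')$ of $\Pi$, by solving one linear
  program for each variable.  It is a vertex of $\Pi$.  The constraints
  of $\Pi$ have coefficients in $\{0,\pm1\}$, and their right-hand sides
  are $0$, $1$, $b(u)+1$, or $z_R(v)$.  The size of this point is
  therefore polynomially bounded, independently of the numbers in the
  given plan.

  The new plan is acyclic.  Indeed, by \eqref{eq:F} no arc in the support
  of $f'$ leaves $B$, so a directed cycle in this support avoids $B$ or
  lies inside $B$.  In the first case all its arcs are in $F$, which has
  no directed cycle.  In the second case, decreasing $f'$ along the cycle
  gives a smaller point of $\Pi$.

  Let $B'$ and $F'$ be defined from the new plan.  As no arc in the
  support of $f'$ leaves $B$, we have $B\subseteq B'$, and hence
  $F'\subseteq\{e\in F: f'(e)>0\}$.  If $f'$ vanishes on some arc of $F$,
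  then $|F'|<|F|$, and we repeat the step with the new plan.  This happens
  at most $|E|$ times.  Otherwise $f'$ is positive on all of $F$.  Every
  vertex of $A$ reaches $R$ by arcs of $F$, so $B'=B$ and $F'=F$.  The new
  plan then has the same neighborhood and the same order of variables as
  the old one, and it is locally optimal.
\end{proof}

\section{The approximation algorithm}\label{sec:alg}
The exchange rules leave the set $R$ unchanged.  Their purpose is to
produce a full vertex, which can then be settled.

\paragraph{Reduction Rule:} Let $v$ be a full vertex of an acyclic plan
for $R$.  Add $v$ to $R$ and keep $f$.  Discard the variables $g(e)$ of
the arcs entering $v$, and set $g(e)=x(e)$ for every arc $e$ from $v$ to
an open vertex.  Redefine $s$ so that \eqref{p2} holds.

\begin{lemma}\label{lem:safe}
  The reduction rule gives an acyclic plan for $R\cup\{v\}$.
\end{lemma}
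\begin{proof}
  Since $f$ is unchanged, acyclicity and \eqref{p3} are preserved, and
  \eqref{p1} extends to the full vertex $v$.  For each remaining open
  vertex $w$, both sides of \eqref{p4} increase by the sum of $x$ over
  the arcs from $v$ to $w$.  It remains to see that $s\ge 0$.  For
  $u\in R$ the value $g^+(u)$ has not increased.  For $v$, condition
  \eqref{p3} of the old plan and \eqref{eq:lp} give
  \[
    f^+(v)+g^+(v)\le 1+x^+(v)\le b(v)+1. \qedhere
  \]
\end{proof}

Once every vertex is settled, the plan can be rounded without loss.

\begin{lemma}\label{lem:round}
  From an acyclic plan for $V$ we can find in polynomial time an
  out-branching rooted at $r$ in which every vertex $v$ has out-degree at
  most $b(v)+1$.
\end{lemma}
\begin{proof}
  Consider the nonnegative vectors $y$ on the support of $f$ with
  $y^-(v)=1$ for all $v\ne r$ and $y^+(v)\le b(v)+1$ for all $v$.  This
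  is a bipartite transportation problem between tails and heads.  Its
  data are integers and $f$ is a solution, so a maximum flow computation
  finds an integral solution.  That solution selects exactly one arc
  entering each $v\ne r$.  The selected arcs contain no directed cycle,
  so following them backward from any vertex leads to $r$.
\end{proof}

We now show that the reduction rule applies to every locally optimal
plan.  The following lemma is the only place where the cut constraints of
\eqref{eq:lp} are used.

\begin{lemma}\label{lem:two}
  If a locally optimal plan has no full vertex, then every pocket and
  every vertex of $A$ is incident to at least two two-way edges of
  $\Gamma$.
\end{lemma}
\begin{proof}
  We have $f^+(v)\le f^-(v)<1$ for all $v\in N$.  Hence $f(e)<1$ for
  every arc $e$ with an open end.

  Let $v\in A$.  The first arc of a path from $v$ to $R$ in the support
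  of $f$ belongs to $F$.  Since $f^-(v)\ge f^+(v)>0$, some arc entering
  $v$ also belongs to $F$.  These two arcs give two-way edges at $v$.

  Let $S$ be a pocket.  By Lemma~\ref{lem:exchange}, Rule~\ref{rule:1} is
  not applicable, so $g^-(v)=0$ for all $v\in S$.  Therefore
  \begin{align*}
    f(\delta^-(S)) &\ge \sum_{v\in S}\bigl(f^-(v)-f^+(v)\bigr)
    && (\text{arcs inside $S$ cancel})\\
    &\ge \sum_{v\in S} z_R(v) && (\text{by \eqref{p4}})\\
    &= x(\delta^-(S)) && (\text{all arcs entering $S$ come from $R$})\\
    &\ge 1 && (\text{by \eqref{eq:lp}}).
  \end{align*}
  Each arc entering $S$ is an entry and carries less than one unit, so at
  least two of them carry positive flow.
\end{proof}

\begin{lemma}\label{lem:full}
  Every locally optimal plan for a set $R\ne V$ has a full vertex.
\end{lemma}
\begin{proof}
  Suppose that no vertex is full.  We walk in $\Gamma$, starting at the
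  node that represents $t$, and never leave a node by the edge on which
  we have just arrived.  The walk can always be continued.
  \begin{itemize}
  \item At a vertex of $B_1$, take its parent edge.
  \item At a pocket or a vertex of $A$, take a two-way edge provided by
    Lemma~\ref{lem:two}.
  \item At a node $\inn{u}$ we have arrived by a two-way edge $e$, so
    $0<f(e)<1$.  By \eqref{p1}, another arc $e'$ entering $u$ has
    $0<f(e')<1$.  It belongs to $F$, and thus gives a two-way edge.
  \item At a node $\out{u}$ we have also arrived by a two-way edge $e$.
    The right-hand side of \eqref{p2} is an integer and $f(e)$ is not.
    So a second variable in this equation is not an integer, and in
    particular it is positive.  If it is in group (i) or (ii), it gives a
    relief edge leaving $\out{u}$.  Otherwise it is $f(e')$, where $e'$
    is an entry or belongs to $F$.  Since $f(e')\le 1$ by \eqref{p1} and
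    \eqref{p3}, it gives a two-way edge.
  \end{itemize}
  Stop when a node is visited for the second time.  The part of the walk
  between the two visits repeats no other node.  It repeats no edge
  either, because consecutive edges are distinct.  It is therefore a cycle
  of $\Gamma$, and Rule~\ref{rule:2} is applicable.  By
  Lemma~\ref{lem:exchange}, this contradicts local optimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Start with $R=\{r\}$, $f=0$, $g=x$ on the arcs leaving $r$, and
  $s(r)=b(r)+1-x^+(r)$.  This is an acyclic plan.  While $R\ne V$, make
  the plan locally optimal by Theorem~\ref{thm:local}, and apply the
  reduction rule to a full vertex, which exists by Lemma~\ref{lem:full}.
  By Lemma~\ref{lem:safe}, after $n-1$ rounds we have an acyclic plan for
  $V$.  All plans that occur have polynomial size, so each round takes
  polynomial time.  Lemma~\ref{lem:round} now gives the out-branching.
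\end{proof}

\section{Degree bounds from connectivity}\label{sec:conn}
In this section the exchanges are made on out-branchings rooted at $r$,
which we simply call {\em trees}.  Each vertex $v$ has a nonnegative
integer capacity $c(v)$.  It is {\em saturated} in a tree $T$ if
$d^+_T(v)\ge c(v)$, and {\em overloaded} if $d^+_T(v)>c(v)$.  The
{\em excess} of $T$ is $\sum_v\max\{0,d^+_T(v)-c(v)\}$.  For
$W\subseteq V$, let $P_T(W)$ be the union of the paths of $T$ from $r$ to
the vertices of $W$.  We write $P_T(v)$ for $P_T(\{v\})$.

\begin{exrule}\label{rule:3}
  If $uy$ is an arc of $D$ such that $u$ is not saturated and $y$ is not
  on $P_T(u)$, then {\em move} $y$ to $u$; that is, replace the arc of $T$
  entering $y$ by $uy$.
\end{exrule}
The result is again a tree.  Its excess is no larger than before, and it
is smaller if the former parent of $y$ was overloaded.

\begin{lemma}\label{lem:structure}
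  Let every vertex of $D$ be reachable from $r$, and suppose that no tree
  has excess zero.  Then there are a nonempty set $W\subseteq V$ and a set
  $E_0$ of $p\le|W|-1$ arcs with tails in $W$, such that at least
  $c(W)-p+1$ source components of $D-W$ contain neither $r$ nor the head
  of an arc of $E_0$.
\end{lemma}
\begin{proof}
  A {\em $W$-variant} of a tree $T$ is a tree obtained from it by a
  possibly empty sequence of applications of Rule~\ref{rule:3}, none of
  which moves a vertex of $P_T(W)$.  Every $W$-variant $T'$ satisfies
  $P_{T'}(W)=P_T(W)$.  Call a pair $(T,W)$ {\em rigid} if $T$ has minimum
  excess, $W$ contains a vertex overloaded in $T$, and all vertices of $W$
  are saturated in all $W$-variants of $T$.

  In a tree of minimum excess, no move takes a child from an overloaded
  vertex $w$.  So such a tree forms a rigid pair with $\{w\}$.  Choose a
  rigid pair $(T,W)$ with $|W|$ maximum, and let $P=P_T(W)$.  In passing
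  to a $W$-variant, a vertex of $W$ never gains a child, since it is
  saturated.  It never loses one either, since this would lower the
  excess or leave the vertex unsaturated.  Hence
  \begin{equation}\label{eq:children}
    \text{each vertex of $W$ has the same children in all $W$-variants of $T$.}
  \end{equation}

  Let $y$ be a vertex outside $P$ whose parent is in $W$, and let $Z_y$
  consist of $y$ and its descendants in $T$.  The set $Z_y$ avoids $P$,
  and the sets for different choices of $y$ are disjoint.  We claim that
  every vertex that reaches $y$ in $D-W$ lies in $Z_y$.

  Otherwise $D-W$ has a path $q_0q_1\cdots q_\ell$ with $q_0\notin Z_y$,
  $q_1,\dots,q_\ell\in Z_y$, and $q_\ell=y$.  Let $i<\ell$ be the largest
  index for which some $W$-variant $T'$ of $T$ has a path $P_{T'}(q_i)$
  that avoids $q_{i+1},\dots,q_\ell$.  Such an index exists, as $P_T(q_0)$
  avoids $Z_y$.  By the maximality of $W$, the pair $(T',W\cup\{q_i\})$ is
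  not rigid.  But $T'$ has minimum excess, $W$ still contains an
  overloaded vertex by \eqref{eq:children}, and every
  $(W\cup\{q_i\})$-variant of $T'$ is a $W$-variant of $T$.  So $q_i$ must
  be unsaturated in one of these variants, say $T''$.  We have
  $P_{T''}(q_i)=P_{T'}(q_i)$, and $q_{i+1}$ is not in $P$.  Thus we can
  move $q_{i+1}$ to $q_i$ in $T''$, if it is not a child of $q_i$ already,
  and obtain a $W$-variant of $T$.  If $i+1=\ell$, this contradicts
  \eqref{eq:children}.  If $i+1<\ell$, the new path from $r$ to $q_{i+1}$
  avoids $q_{i+2},\dots,q_\ell$, contradicting the choice of $i$.  This
  proves the claim.

  Each $y$ is reachable from some source component of $D-W$, and by the
  claim this component lies in $Z_y$.  Let $E_0$ be the set of arcs of $P$
  with tail in $W$, and let $p=|E_0|$.  The number of choices of $y$ is
  \[
    \sum_{w\in W}d^+_T(w)-p\ge c(W)+1-p.
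  \]
  The corresponding components are distinct and avoid $P$, which contains
  $r$ and the heads of all arcs of $E_0$.

  Finally, every vertex of $P$ is in $W$ or has a descendant in $W$.  Map
  each arc of $E_0$ to a nearest vertex of $W$ at or below its head.  The
  arc is the last arc of $E_0$ on the path from $r$ to its image, so the
  map is injective.  It misses any vertex of $W$ of minimum depth, and
  hence $p\le|W|-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:win}]
  Let $c=b+1$.  If no tree has excess zero, then
  Lemma~\ref{lem:structure} gives a nonempty set $W$ for which at least
  $b(W)+|W|-p+1\ge b(W)+2$ source components of $D-W$ avoid $r$.  This
  contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
  (1) Let $c(v)=\lceil (d^+_D(v)-1)/k\rceil+1$, so that
  $k\,c(v)\ge d^+_D(v)+k-1$.  Suppose that no tree has excess zero, and
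  take $W$ and $E_0$ from Lemma~\ref{lem:structure}.  Each component given
  by the lemma is entered by at least $k$ arcs of $D$.  These arcs have
  their tails in $W$, and none is in $E_0$.  Therefore
  \[
    \sum_{w\in W}d^+_D(w)\ \ge\ k\bigl(c(W)-p+1\bigr)+p\ \ge\
    \sum_{w\in W}d^+_D(w)+(k-1)(|W|-p)+k,
  \]
  which is impossible because $p<|W|$.

  (2) Write $d-2=mk+\rho$ with $0\le\rho<k$, so that
  $\lceil (d-1)/k\rceil+1=m+2$.  We first allow parallel arcs.  Take a
  {\em center} $o$ and attach to it two disjoint {\em halves}, each built
  as follows.
  \begin{itemize}
  \item There are a {\em hub} $h$ and $k$ internally disjoint paths from
    $o$ to $h$, each with $k$ internal vertices.  We call these
    {\em path vertices}.  The hub has $k$ arcs to every path vertex of its
    half.
  \item Each path has a {\em collector}, a new vertex that receives one
    arc from each of its $k$ path vertices.
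  \item Each path vertex has $m$ new {\em private} vertices and sends $k$
    arcs to each of them.  It also sends $\rho$ arcs to $o$.
  \item The hub, the collectors, and the private vertices send $k$ arcs
    each to $o$.
  \end{itemize}
  Every path vertex has out-degree $2+mk+\rho=d$.

  This digraph is $k$-arc-strong.  Consider first a nonempty set $S$ with
  $o\notin S$.  If $S$ contains a hub, then each of the $k$ paths to that
  hub enters $S$.  If it contains a path vertex but no hub, then it is
  entered by $k$ arcs from a hub.  Otherwise it is entered by at least $k$
  arcs from path vertices.  For sets containing $o$, it suffices that every
  other vertex has $k$ arc-disjoint paths to $o$.  This is clear except for
  a path vertex.  There, all $d\ge k$ outgoing arcs extend to arc-disjoint
  paths to $o$.  At most two of these paths use the collector, which has
  $k\ge 2$ arcs to $o$.

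  To obtain a simple digraph, replace each vertex other than the path
  vertices by a complete digraph on more than $k$ vertices, called its
  {\em clique}.  Make the clique large enough to attach the incident arcs to
  distinct vertices.  A set that splits a clique is entered by at least $k$
  arcs, so the digraph remains $k$-arc-strong.  The path vertices keep
  out-degree $d$.

  Let $T$ be an out-branching with any root, and consider a half that does
  not contain the root.  This half can be entered only from the clique of
  $o$, at the start of one of its $k$ paths.  The cliques of its collectors
  and private vertices lead only back to the clique of $o$.  Hence the path
  of $T$ from the root to a vertex of least depth in the clique of $h$
  traverses one of the $k$ paths completely.  Each of the $k$ path vertices
  on it has one child along this path, and one in each of its $m$ private
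  cliques.  The clique of the collector can be entered only from these same
  $k$ vertices, so one of them has at least $m+2$ children.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BTY03} J.~Bang-Jensen, S.~Thomass\'e, and A.~Yeo.
  Small degree out-branchings.
  {\em J. Graph Theory}, 42(4):297--307, 2003.

\bibitem{BKN09} N.~Bansal, R.~Khandekar, and V.~Nagarajan.
  Additive guarantees for degree-bounded directed network design.
  {\em SIAM J. Comput.}, 39(4):1413--1431, 2009.

\bibitem{DGG99} Y.~Dinitz, N.~Garg, and M.~X. Goemans.
  On the single-source unsplittable flow problem.
  {\em Combinatorica}, 19(1):17--41, 1999.

\bibitem{EZ00} M.~N. Ellingham and X.~Zha.
  Toughness, trees, and walks.
  {\em J. Graph Theory}, 33(3):125--137, 2000.

\bibitem{FR90} M.~F\"urer and B.~Raghavachari.
  An NC approximation algorithm for the minimum degree spanning tree problem.
  In {\em Proc. 28th Allerton Conference on Communication, Control and
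    Computing}, pages 274--281, 1990.

\bibitem{FR94} M.~F\"urer and B.~Raghavachari.
  Approximating the minimum-degree Steiner tree to within one of optimal.
  {\em J. Algorithms}, 17(3):409--423, 1994.

\bibitem{Has22} M.~Hasanvand.
  Spanning trees and spanning closed walks with small degrees.
  {\em Discrete Math.}, 345, 2022.

\bibitem{Hax95} P.~E. Haxell.
  A condition for matchability in hypergraphs.
  {\em Graphs Combin.}, 11(3):245--248, 1995.

\bibitem{KKRR04} P.~N. Klein, R.~Krishnan, B.~Raghavachari, and R.~Ravi.
  Approximation algorithms for finding low-degree subgraphs.
  {\em Networks}, 44(3):203--215, 2004.

\bibitem{KR01} R.~Krishnan and B.~Raghavachari.
  The directed minimum-degree spanning tree problem.
  In {\em Proc. FSTTCS}, LNCS 2245, pages 232--243, 2001.

\bibitem{LNSS09} L.~C. Lau, J.~Naor, M.~R. Salavatipour, and M.~Singh.
  Survivable network design with degree or order constraints.
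  {\em SIAM J. Comput.}, 39(3):1062--1087, 2009.

\bibitem{LWCC14} W.~Li, J.~Wang, J.~Chen, and Y.~Cao.
  A $2k$-vertex kernel for maximum internal spanning tree.
  arXiv:1412.8296, 2014.

\bibitem{SL15} M.~Singh and L.~C. Lau.
  Approximating minimum bounded degree spanning trees to within one of optimal.
  {\em J. ACM}, 62(1):1:1--1:19, 2015.

\bibitem{Win89} S.~Win.
  On a connection between the existence of $k$-trees and the toughness of a graph.
  {\em Graphs Combin.}, 5:201--205, 1989.
\end{thebibliography}

\end{document}
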